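\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\inv}{inv}
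\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Ql}{\QQ_\ell}
\newcommand{\Zl}{\ZZ_\ell}
\newcommand{\QQbar}{\overline{\QQ}}
\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
\newcommand{\Pif}{\Pi_{\mathrm{f}}}
\newcommand{\Hf}{H^1_{\mathrm{f}}}
\newcommand{\Hg}{H^1_{\mathrm{g}}}
\newcommand{\He}{H^1_{\mathrm{e}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\cris}{\mathrm{cris}}
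\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Si}{\mathrm{Si}}
\newcommand{\uPhi}{\underline{\Phi}}
\newcommand{\uchi}{\underline{\chi}}
\newcommand{\wZ}{\widetilde{Z}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Lemma--Eisenstein classes for $\GSp_4$ lie on a single line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 Loeffler and Zerbes have shown that the Euler system classes of a generic cohomological automorphic representation of $\GSp_4$ are multiples of one canonical class, provided that an auxiliary weight and an auxiliary pair of Dirichlet characters are held fixed. We remove this proviso: the classes for all auxiliary weights, characters and test data together span a space of dimension at most one. This holds for every non-CAP representation and every prime $p$, with no hypothesis on ordinarity, ramification or the Galois image. Where the $p$-adic regulator formula is available, we identify the constants of proportionality with critical values of the spin $L$-function. We also prove that the classes vanish for non-generic representations of arbitrary central character.
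\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

 The Euler system for $\GSp_4$ of Loeffler, Skinner and Zerbes \cite{LSZ} is obtained by pushing forward a product of two $\GL_2$ Eisenstein classes. Three kinds of choice go into a class in a given Galois cohomology group: an integer $r$, which distributes the weight between the two Eisenstein classes; their characters $\uchi = (\chi_1, \chi_2)$; and local test data at each prime. The main theorem of Loeffler and Zerbes \cite{LZ} disposes of the third choice. It leaves infinitely many classes, one for each $(r, \uchi)$, and local multiplicity one gives no means of comparing them.

 Here we show that all of these classes are proportional. The reason is global: each of them, if non-zero, forces a Selmer group containing all the others to be one-dimensional.

\subsection{Main results}

 Let $\Pi$ be a cuspidal, non-CAP automorphic representation of $\GSp_4/\QQ$ with finite-order central character $\chi_\Pi$, cohomological of weight $(r_1, r_2)$, where $r_1 \ge r_2 \ge 0$. Let $p$ be any prime, and let $V_\Pi$ be the $p$-adic Galois representation cut out by $\Pif$ in the cohomology of the Siegel threefold. Fix an integer $0 \le q \le r_2$. For each $0 \le r \le r_1 - r_2$, the Lemma--Eisenstein map $\mathcal{LE}^{[q,r]}$ of \cite{LSZ}, followed by a modular parametrisation, produces classes in $H^1(\QQ, V_\Pi^*(-q))$. We write
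 \[ \cZ(\Pi, q) \subseteq H^1(\QQ, V_\Pi^*(-q)) \]
 for their span, taken over all $r$, all Schwartz functions, all elements of the Hecke algebra and all modular parametrisations.

 Call $(r, \uchi)$ \emph{admissible} if $0 \le r \le r_1 - r_2$, $\chi_1\chi_2 = \chi_\Pi$ and $\chi_2(-1) = (-1)^{r_2 - q + r}$. When $\Pif$ is generic, \cite[Theorem A]{LZ} shows that $\cZ(\Pi, q)$ is spanned by classes $z_{\can}^{[\Pi, q, r]}(\uchi)$ indexed by the admissible pairs.

 We shall see that $V_\Pi$ is semisimple. Let $V_\Pi^\circ$ be its irreducible summand containing the two middle Hodge--Tate weights $-r_2-1$ and $-r_1-2$, or $0$ if these weights do not occur. If $\Pi$ is of general type, then $V_\Pi$ is conjecturally irreducible, in which case $V_\Pi^\circ = V_\Pi$; we do not assume this.

 \begin{introtheorem}[\S\ref{ss:proofA}]\label{thmA}
  For every $\Pi$, $p$ and $q$ as above,
  \[ \dim \cZ(\Pi, q) \le 1. \]
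  Moreover, $\cZ(\Pi, q) \subseteq \Hf(\QQ, V_\Pi^{\circ *}(-q))$. If $\cZ(\Pi, q) \ne 0$, then this inclusion is an equality and $\Hf(\QQ, V^\circ_\Pi(1+q)) = 0$.
 \end{introtheorem}

 We allow $p = 2$, arbitrary ramification at $p$, and arbitrarily small Galois image. The Selmer bounds of \cite[\S 11]{LSZ} and \cite{LZ26} require $\Pi$ to be unramified and ordinary at $p$ and to have big image, so they do not give this statement.

 \begin{introtheorem}[\S\ref{ss:proofB}]\label{thmB}
  If $\Pi_\ell$ is non-generic for some finite prime $\ell$, then $\cZ(\Pi, q) = 0$.
 \end{introtheorem}

 This was proved in \cite[Theorem B]{LZ} when $\chi_\Pi$ is a square, and predicted there in general. No branching theory for spin groups is needed: it is enough to know that tempered non-generic representations are theta lifts from an anisotropic quadratic space.

 Our last result determines the position of the canonical classes on the line of Theorem \ref{thmA}. Write $\Lambda(-, s)$ for the completed spin $L$-function.

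 \begin{introtheorem}[\S\ref{ss:proofC}]\label{thmC}
  Suppose that $\Pi$ is globally generic, of general type, and unramified and Klingen-ordinary at $p$, and that $r_1 - r_2 \ge 3$. There is a unique class $z_{\univ}^{[\Pi, q]} \in \cZ(\Pi, q)$ such that
  \[ z_{\can}^{[\Pi, q, r]}(\uchi) = \epsilon(r, \uchi)\, \Lambda\left(\Pi \otimes \chi_2^{-1}, \tfrac{1 - r_1 + r_2}{2} + r\right) \cdot z_{\univ}^{[\Pi, q]} \]
  for every admissible $(r, \uchi)$ with $\uchi$ unramified at $p$. Here $\epsilon(r, \uchi) = \pm 1$ is the normalising sign \eqref{eq:sign}.
 \end{introtheorem}

 For instance, a zero of $L(\Pi \otimes \chi_2^{-1}, s)$ at the centre forces the corresponding global class to vanish. No $p$-adic $L$-value is assumed to be non-zero.

 The model for Theorem \ref{thmC} is Kato's elimination of the auxiliary data from his zeta elements \cite[Theorem 12.5]{Kato}. The closest result for $\GSp_4$ is \cite[Theorem B]{LZ26}, which produces an Euler system mapping to the one-variable $p$-adic $L$-function when $\Pi$ has level one, is Borel-ordinary, has big image and satisfies $r_1 - r_2 \ge 6$. We borrow from there the principle, going back to Mazur and Rubin \cite{MR}, that an Euler system with too strong a local condition at $p$ must vanish.

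 \begin{remark}
  The extra hypotheses of Theorem \ref{thmC} are those of the regulator formula \cite[Theorem A]{LZ26}. We expect the same proportionality for all $p$ and all $\uchi$, but do not prove it. Nor do we prove that $\cZ(\Pi, q) \ne 0$ for generic $\Pi$.
 \end{remark}

 \subsubsection*{Methods and related work}
 Kolyvagin's method, in the form given by Rubin \cite{Rubin}, needs a Galois element with one-dimensional coinvariants. Such elements can fail to exist; see \cite{Studnia} for Rankin--Selberg examples, and \cite{HR} for Iwasawa-theoretic bounds without big-image hypotheses. Since we only need dimensions, we give a direct argument using an element with \emph{no} coinvariants. It rests on two classical ideas: norms from a cyclic extension are annihilated by the associated height pairing \cite{MT}, and heights can be computed from mixed extensions \cite{Nek}. The device of letting the Frobenius elements of auxiliary primes converge, while keeping the associated characters trivial at the bad places, also appears in the work expounded in \cite{pconv}. Our test data at auxiliary primes are taken from \cite{LSZ}.

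\subsection{Notation and conventions}

 \begin{itemize}
  \item As in \cite{LZ}, $G = \GSp_4$ is defined by the antidiagonal symplectic form, $\mu$ is its multiplier, and $H = \GL_2 \times_{\GL_1} \GL_2$ is embedded in $G$ with the first factor acting on the coordinates $1, 4$ and the second on $2, 3$.
  \item We put $\tau(x) = \diag(x, x, 1, 1)$ and $n(u) = 1 + u(E_{13} + E_{24})$. If $N_H$ is the upper unitriangular subgroup of $H$, the unipotent radical of the Siegel parabolic is $N_{\Si} = N_H \times \{n(u)\}$.
  \item $\psi$ is the additive character of conductor $1$ used in \cite{LZ}, and Dirichlet characters are made adelic as there. Haar measures give volume $1$ to integral points.
  \item We fix an isomorphism $\CC \cong \QQbar_p$ and take coefficients in this field. Whenever lattices occur, we descend to a sufficiently large finite extension $L/\Qp$, with ring of integers $\cO$.
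  \item The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and $\Frob_\ell$ is an arithmetic Frobenius. \'Etale cohomology over a number field means continuous \'etale cohomology.
 \end{itemize}

\section{Local periods}

 In this section $\pi$ is an irreducible tempered representation of $G(\Ql)$, the $\chi_i$ are finite-order characters of $\Ql^\times$ whose product is the central character of $\pi$, and $s_1, s_2 \le 0$ are real numbers.

\subsection{Zeta integrals}

 Let $\cS$ be the Schwartz space of $\Ql^2$, with $\GL_2(\Ql)$ acting by right translation, and let $\cS_0$ be the subspace of functions vanishing at the origin. A \emph{period} on $\pi$ is a linear form $\fz$ on $\pi \otimes \cS \otimes \cS$ such that
 \begin{equation}\label{eq:period}
  \fz(hw, h\uPhi) = |\det h|^{-s_1 - s_2} \fz(w, \uPhi), \qquad
  \fz(w, (a_1, a_2)\uPhi) = \prod_{i} |a_i|^{-2s_i}\chi_i(a_i)^{-1} \cdot \fz(w, \uPhi)
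 \end{equation}
 for $h \in H(\Ql)$ and scalar matrices $a_1, a_2$. For generic $\pi$, realised in its Whittaker model, we use the following facts.

 \begin{enumerate}
  \item[(Z1)] The periods form a one-dimensional space, with basis the normalised zeta integral $\wZ$. If $\pi$ and the $\chi_i$ are unramified, then $\wZ(w^{\sph}, \ch(\Zl^2 \times \Zl^2)) = 1$. See \cite[Theorem 2.3.3 and \S 4.3]{LZ}.

  \item[(Z2)] Let $w_2 = \left(1, \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0\end{smallmatrix}\right)\right) \in H$, and let $B_w(g)$ be the value at $s = s_1 - s_2 + \frac12$ of the entire function
  \[ \frac{1}{L(\pi \otimes \chi_2^{-1}, s)} \int_{\Ql^\times}\int_{\Ql} w\big(\tau(x)(1 + yE_{32}) w_2 g\big)\, \chi_2(x)^{-1}|x|^{s - 3/2}\, dy\, d^\times x. \]
  Then $B_w$ is left $N_H$-invariant and $B_w(n(u)g) = \psi(u)B_w(g)$. In the unramified case $B_{w^{\sph}}(1) = 1$. Moreover, $\wZ(w, \uPhi)$ is the value at $s = s_1 + s_2$ of the analytic continuation of
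  \[ \frac{1}{L(\pi, s - \frac12)} \int_{(N_H \backslash H)(\Ql)} B_w(h)\, \uPhi\big((0,1)h_1, (0,1)h_2\big)\, |\det h|^{s}\, dh. \]
  See \cite[Proposition 8.4]{LPSZ}, \cite[\S 4]{Loe} and \cite[Proposition 4.3.1]{LZ}.
 \end{enumerate}

\subsection{Non-generic representations}

 \begin{proposition}\label{prop:nongeneric}
  If $\pi$ is not generic, every period on $\pi$ is zero.
 \end{proposition}

 \begin{proof}
  We first show that the $N_H$-coinvariants of $\pi$ coincide with its $N_{\Si}$-coinvariants. By \cite[Theorem 5.6(i)]{GT}, a tempered non-generic representation is a theta lift from the orthogonal similitude group of the quaternion division algebra $D$ over $\Ql$. So $\pi$ is a quotient of the Weil representation on $C_c^\infty(D^2 \times \Ql^\times)$. In this model the element of $N_{\Si}$ with upper right block $\left(\begin{smallmatrix} u & b \\ b' & u \end{smallmatrix}\right)$ acts as multiplication by
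  \[ (x, y, \lambda) \longmapsto \psi\big(\lambda\,(b \operatorname{Nm}(x) + u \Tr(x \bar y) + b' \operatorname{Nm}(y))\big). \]
  Passing to $N_H$-coinvariants amounts to restricting functions to the locus $\operatorname{Nm}(x) = \operatorname{Nm}(y) = 0$. There $x = y = 0$, so $n(u)$ acts trivially, as required.

  Now let $\fz$ be a period, and put $\fy(w, \uPhi) = \fz(w, \widehat{\uPhi})$, using the symplectic Fourier transform in each factor. Since $\widehat{g\Phi} = |\det g|^{-1}\, (g/\det g)\widehat{\Phi}$, we have
  \[
   \fy(hw, h\uPhi) = \chi_1\chi_2(\det h)|\det h|^{s_1 + s_2 - 2}\fy(w, \uPhi), \qquad
   \fy(w, (a_1, a_2)\uPhi) = \prod_i |a_i|^{2s_i - 2}\chi_i(a_i) \cdot \fy(w, \uPhi).
  \]
  The characters $|\cdot|^{2s_i - 2}\chi_i$ are non-trivial, and $\Phi - a\Phi \in \cS_0$ for every scalar matrix $a$. Hence $\fy$ is determined by its restriction to $\pi \otimes \cS_0 \otimes \cS_0$.

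  The group $H(\Ql)$ is transitive on $(\Ql^2 - 0)^2$, the stabiliser of $((0,1),(0,1))$ is $N_H \cdot \tau(\Ql^\times)$, and $h$ scales the additive Haar measure by $|\det h|^2$. By Frobenius reciprocity, the restriction of $\fy$ corresponds to an $N_H$-invariant linear form $\lambda$ on $\pi$ with
  \[ \lambda(\tau(x) w) = \chi_1\chi_2(x)|x|^{s_1 + s_2}\lambda(w). \]
  By the first paragraph, $\lambda$ factors through the unnormalised Jacquet module $\pi_{N_{\Si}}$. Casselman's criterion shows that the eigenvalues of $\tau(\ell)$ on this module have absolute value at most $\ell^{-3/2}$. Since $|\ell|^{s_1 + s_2} \ge 1$, we conclude that $\lambda = 0$.
 \end{proof}

\subsection{An explicit formula at unramified primes}\label{ss:tamedata}

 \begin{notation}
  Put $\eta = n(1/\ell)$, $\Phi_\ell = \ch(\ell^2\Zl \times (1 + \ell^2\Zl))$ and $\uPhi_\ell = \Phi_\ell \otimes \Phi_\ell$. Let
  \[ U'_\ell = \{ g \in G(\Zl) : \mu(g) \equiv 1 \bmod \ell \}, \qquad
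   J_\ell^+ = \{ h \in H(\Zl) : (0,1)h_i \equiv (0,1) \bmod \ell^2 \text{ for } i = 1, 2\}, \]
  and let $J_\ell = J_\ell^+ \cap U'_\ell$, a subgroup of index $\ell - 1$ in $J_\ell^+$.
 \end{notation}

 The group $J_\ell$ fixes $\uPhi_\ell$, and $\eta^{-1} J_\ell \eta \subset U'_\ell$. Indeed, in $2 \times 2$ blocks an element of $J_\ell$ has $A \equiv D \equiv 1 \bmod \ell$ and $C \equiv 0 \bmod \ell^2$, and
 \[ \eta^{-1}\begin{pmatrix} A & B \\ C & D \end{pmatrix}\eta = \begin{pmatrix} A - C/\ell & B + (A - D)/\ell - C/\ell^2 \\ C & D + C/\ell\end{pmatrix}. \]

 Let $\omega$ be a finite-order character of $\Ql^\times$, trivial on $-1$ and on $1 + \ell\Zl$. For $w \in \cW(\pi)$ put $w_\omega = w \cdot (\omega \circ \mu) \in \cW(\pi \otimes \omega)$. Set
 \[ \mathfrak{g}(\omega) = \sum_{x \in (\ZZ/\ell)^\times} \omega(x)\big(1 - \psi(x/\ell)\big), \qquad\text{so that } \mathfrak{g}(1) = \ell. \]

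 \begin{lemma}\label{lem:tame}
  Suppose $\pi$ is unramified. The zeta integral for $\pi \otimes \omega$ and $(\chi_1\omega, \chi_2\omega)$ satisfies
  \[ \wZ(w^{\sph}_\omega - \eta w^{\sph}_\omega, \uPhi_\ell) = \frac{\vol(J_\ell)\, \mathfrak{g}(\omega)}{L(\pi \otimes \omega, s_1 + s_2 - \frac12)} \]
  if $\chi_1$ and $\chi_2$ are unramified. Otherwise it vanishes on these data.
 \end{lemma}

 \begin{proof}
  Write $w = w^{\sph}_\omega - \eta w^{\sph}_\omega$, a vector fixed by $J_\ell$. For $x, y \in \Zl^\times$, the element $\diag(x, y, x, y)$ of $H$ commutes with $\eta$, so it multiplies $w$ by $\omega(xy)$. It acts on $\uPhi_\ell$ in the same way as the pair of scalars $(y, x)$. So \eqref{eq:period} gives $\wZ(w, \uPhi_\ell) = \chi_1(y)^{-1}\chi_2(x)^{-1}\wZ(w, \uPhi_\ell)$, which proves the second assertion.

  Assume that the $\chi_i$ are unramified, and let $B$ be the function $B_{w^{\sph}}$ for $(\pi, \uchi)$. The twists by $\omega$ cancel in the first integral of (Z2), so $B_w(g) = \omega(\mu(g))(B(g) - B(g\eta))$. Thus
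  \[ B_w(\tau(x)) = \omega(x)\big(1 - \psi(x/\ell)\big)B(\tau(x)). \]
  Right invariance under $n(\Zl)$ shows that $B(\tau(x)) = 0$ for $x \notin \Zl$. So the displayed function is supported on $\Zl^\times$, where $B(\tau(x)) = 1$. In the second integral of (Z2), the Schwartz function cuts out $N_H \tau(\Ql^\times) J_\ell^+ = N_H\tau(\Ql^\times)J_\ell$. That integral therefore equals
  \[ \vol(J_\ell^+) \int_{\Ql^\times} B_w(\tau(x))|x|^{s - 2}\, d^\times x = \vol(J_\ell)\,\mathfrak{g}(\omega). \qedhere \]
 \end{proof}

\section{Euler system classes}

 We return to the global setting of the introduction, and put $k = r_1 + r_2 + 3$.

\subsection{Galois representations}\label{ss:galois}

 We use the following standard facts; see \cite[\S\S 3.1--3.4]{LZ}, \cite[\S 10.1]{LSZ} and \cite{Wei}, together with \cite{Car} for temperedness at ramified primes and \cite[Corollary 1.3]{BC} for the sign of the pairing.

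 Every $\Pi_\ell$ is tempered. There is a semisimple four-dimensional representation $\rho_\Pi$ of $G_\QQ$, preserving a symplectic form up to an odd character. It is de Rham at $p$, with Hodge--Tate weights $\{0, -r_2-1, -r_1-2, -k\}$. If $\ell \ne p$ and $\Pi_\ell$ is unramified, then $\rho_\Pi$ is unramified at $\ell$ and pure of weight $k$, and
 \[ \det(1 - \ell^{-s}\Frob_\ell^{-1} \mid \rho_\Pi) = L(\Pi_\ell, s - \tfrac k2)^{-1}. \]

 Let $Y_G$ be the Siegel threefold and $\cV$ the coefficient sheaf of weight $(r_1, r_2)$. We suppress the twist by a power of $\|\mu\|$ which makes $\Pif$ occur in cohomology, and we realise $\Pif$ in its Whittaker model when it is generic. By definition,
 \[ V_\Pi = \Hom_{G(\Af)}\big(\Pif, H^3_{c}(Y_{G, \QQbar}, \cV)\big). \]
 The spherical Hecke eigensystem of $\Pi$ occurs only in degree $3$, and does not occur in boundary cohomology. If $\Pi$ is of general type, the semisimplification of $V_\Pi$ is $\rho_\Pi$. Otherwise $\Pi$ is of Yoshida type, and $V_\Pi$ is a two-dimensional summand of $\rho_\Pi$.

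 \begin{lemma}\label{lem:summands}
  Either $\rho_\Pi$ is irreducible, or it is the sum of two irreducible odd two-dimensional representations, with Hodge--Tate weights $\{0, -k\}$ and $\{-r_2-1, -r_1-2\}$. In both cases $V_\Pi$ is semisimple.
 \end{lemma}

 \begin{proof}
  The determinant of a constituent is a power of $\varepsilon$ times a finite-order character. By purity, the Hodge--Tate weights of the constituent therefore have average $-k/2$. As $r_2 + 1 < k/2 < r_1 + 2$, the only possible decomposition is the one stated. Each of the two sets of weights is stable under $j \mapsto -k-j$. So the two summands are orthogonal for the symplectic form, and each has the odd multiplier as its determinant.

  For semisimplicity we may assume that $\dim V_\Pi = 4$. Poincar\'e duality and the isomorphism $\Pif^\vee \cong \Pif \otimes \chi_\Pi^{-1}$ identify $V_\Pi$ with the twist of $V_\Pi^*$ by a character of Hodge--Tate weight $-k$. If $V_1 \subset V_\Pi$ is a proper non-zero subrepresentation, it follows that $V_\Pi$ has a quotient with the same weights as $V_1$. The kernel of the quotient map has the other two weights, so it is a complement to $V_1$.
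 \end{proof}

\subsection{The Lemma--Eisenstein classes}

 Given $r$, put $(t_1, t_2) = (r_1 - q - r,\, r_2 - q + r)$ and $s_i = -t_i/2$. Observe that $s_1 + s_2$ does not depend on $r$. Let $\cS_{(0)}$ be the space of Schwartz functions on $\Af^2 \times \Af^2$ which, for each $i$ with $t_i = 0$, vanish when the $i$-th variable is zero. By \cite[\S 3.5]{LZ}, the space $\cZ(\Pi, q)$ is spanned by the values of bilinear maps
 \[ z^{[\Pi, q, r]} : \Pif \times \cS_{(0)} \to H^1(\QQ, V_\Pi^*(-q)), \]
 with the following properties.

 \begin{enumerate}
  \item[(E1)] Let $U \subset G(\Af)$ be a neat level fixing $w$, let $g \in G(\Af)$ have multiplier $1$, and let $J \subset H(\Af) \cap gUg^{-1}$ be a level fixing $\uPhi$. Write $\iota_g : Y_H(J) \to Y_G(U)$ for the finite morphism induced by $h \mapsto hg$. Then
  \[ z^{[\Pi, q, r]}(gw, \uPhi) = \vol(J)\,\big\langle w, \iota_{g, *}\Eis_{\uPhi}\big\rangle. \]
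  Here $\Eis_{\uPhi}$ is the \'etale realisation of the cup product of the motivic Eisenstein classes of weights $t_1$ and $t_2$, and $\langle w, - \rangle$ is the Abel--Jacobi map followed by the Poincar\'e pairing with $w$. This is \cite[Proposition 3.5.2]{LZ}, applied to $gw$ at a smaller level and pushed forward to level $U$.

  \item[(E2)] The map $z^{[\Pi, q, r]}$ vanishes on the $\uchi^{-1}$-eigenspace of $(\widehat{\ZZ}^\times)^2$ in $\cS_{(0)}$ unless $(r, \uchi)$ is admissible. Its composite with the projection onto this eigenspace satisfies \eqref{eq:period} at every prime \cite[\S 3.5 and Corollary 3.6.2]{LZ}.

  \item[(E3)] If $\Pif$ is generic, and $\wZ_{\uchi}$ denotes the product of the local zeta integrals, then
  \[ z^{[\Pi, q, r]}(w, \uPhi) = \sum_{\uchi} \wZ_{\uchi}(w, \uPhi)\, z_{\can}^{[\Pi, q, r]}(\uchi). \]
  The sum is over the $\uchi$ for which $(r, \uchi)$ is admissible, and has finitely many non-zero terms. This is \cite[Theorem 3.6.4]{LZ}, summed over the eigenspaces.
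 \end{enumerate}

\subsection{Vanishing in the non-generic case}\label{ss:proofB}

 \begin{proof}[Proof of Theorem \ref{thmB}]
  Suppose $\Pi_v$ is non-generic. Let $\fz$ be obtained from $z^{[\Pi, q, r]}$ by projecting to an eigenspace as in (E2) and applying a linear form on the target. We must show that $\fz(x) = 0$ for each $x = w \otimes \uPhi$. Since $\cS_{(0)}$ need not be a tensor product of local spaces, we use an auxiliary prime, as in \cite{HS}.

  Choose $\ell \ne v$ such that $\Pi$ and $\uchi$ are unramified at $\ell$, and $x = x^\ell \otimes x_\ell$ with $x_\ell$ the spherical test data. The vanishing conditions defining $\cS_{(0)}$ then hold for $x^\ell$. So $y \mapsto \fz(x^\ell \otimes y)$ is defined on all of $\Pi_\ell \otimes \cS \otimes \cS$, and it is a multiple of $\wZ$ by (Z1). By Lemma \ref{lem:tame} with $\omega = 1$, there is $y_0 \in \Pi_\ell \otimes \cS_0 \otimes \cS_0$ with $\wZ(y_0) = 1$; the $L$-factor there is finite because $\Pi_\ell$ is unramified and tempered. Hence $\fz(x) = \fz(x^\ell \otimes y_0)$. But $\fz(- \otimes y_0)$ is defined on all test data away from $\ell$, with no vanishing condition. It is therefore zero, by Proposition \ref{prop:nongeneric} at $v$.
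 \end{proof}

 From now on we assume that $\Pif$ is generic.

\subsection{Classes of prime conductor}

 Let $S$ be a finite set of primes containing $2$, $p$ and the primes at which $\Pi$ is ramified.

 \begin{notation}
  For $\ell \notin S$, let $F_\ell$ be the largest subfield of $\QQ(\mu_\ell)$ in which $\infty$ and all primes of $S$ split completely. Put
  \[ W = \rho_\Pi^*(-q), \qquad u(g) = \det(1 - \varepsilon(g)^{-1}g \mid W) \quad (g \in G_\QQ). \]
  Thus $u(\Frob_\ell) = L(\Pi_\ell, s_1 + s_2 - \frac12)^{-1} \ne 0$.
 \end{notation}

 Let $\omega$ be a Dirichlet character mod $\ell$ belonging to $F_\ell$. It is even, and its local components at $S$ are trivial. The function $\omega \circ \mu$ on the set of geometric components of $Y_G$ is fixed by $G_{F_\ell}$. Cup product with this function, together with the bijection $w \mapsto w_\omega$ of Whittaker models, gives a $G_{F_\ell}$-equivariant isomorphism $V_\Pi \to V_{\Pi \otimes \omega}$. We write $\tw_\omega$ for its transpose.

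 \begin{proposition}\label{prop:system}
  Let $(r, \uchi)$ be admissible. Suppose that $S$ also contains the primes at which $\uchi$ is ramified, and a prime $v_0 \nmid 6p$ at which $\Pi$ and $\uchi$ are unramified. Then there are classes $z_\ell \in H^1(\QQ(\mu_\ell), V_\Pi^*(-q))$, for all primes $\ell \notin S$, with the following properties.
  \begin{enumerate}[(a)]
   \item They come from cohomology with coefficients in a $G_\QQ$-stable lattice independent of $\ell$.
   \item They lie in $\Hg$ at the primes above $p$.
   \item $\cores_{\QQ} z_\ell = u(\Frob_\ell)\, z_{\can}^{[\Pi, q, r]}(\uchi)$.
   \item For each character $\omega$ of $\Gal(F_\ell/\QQ)$,
   \[ \sum_{\sigma \in \Gal(F_\ell/\QQ)} \omega(\sigma)\, \sigma(\cores_{F_\ell} z_\ell) = \frac{\mathfrak{g}(\omega_\ell)}{\ell\, L(\Pi_\ell \otimes \omega_\ell, s_1 + s_2 - \frac12)}\, \tw_\omega \res_{F_\ell} z_{\can}^{[\Pi \otimes \omega, q, r]}(\chi_1\omega, \chi_2\omega). \]
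  \end{enumerate}
 \end{proposition}

 In (d), Galois characters are matched with Dirichlet characters through the Galois action on the components of $Y_G$. The sign convention involved plays no role. What matters is that neither $\tw_\omega$ nor the scalar in (d) depends on $(r, \uchi)$.

 \begin{proof}
  \emph{Test data.} For $v \in S$ choose $w_v$, and $\Phi_{i,v}$ in the $\chi_i^{-1}$-eigenspace of $\ZZ_v^\times$, such that $\wZ(w_v, \Phi_{1,v} \otimes \Phi_{2,v}) \ne 0$. We may take the $\Phi_{i,v}$ to be $\cO$-valued and, by \eqref{eq:period}, the $\Phi_{i,p}$ to be supported on $\Zp^2$. At $v_0$ we make the specific choice
  \[ w_{v_0} = w^{\sph}, \qquad \Phi_{i, v_0} = v_0^2 \ch(\ZZ_{v_0}^2) - \ch(v_0^{-1}\ZZ_{v_0}^2), \]
  whose zeta integral is $\prod_i (v_0^2 - v_0^{-t_i}\chi_i(v_0)^{-1}) \ne 0$. Let $\wZ_S$ be the product of these zeta integrals, and let $w$ be the product of the $w_v$ with the spherical vectors outside $S$.

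  Fix a neat level $U = U_S \times G(\widehat{\ZZ}^S) \subset G(\widehat{\ZZ})$ fixing $w$, and a small principal congruence subgroup $J_S \subset U_S \cap H$ fixing all the $\Phi_{i,v}$. Given $\ell$, let $\uPhi$ have the chosen components at $S$, the component $\uPhi_\ell$ of \S\ref{ss:tamedata} at $\ell$, and spherical components elsewhere. Then $\uPhi \in \cS_{(0)}$, because $\Phi_\ell(0) = 0$. Put $J = J_S \times J_\ell \times H(\widehat{\ZZ}^{S \cup \{\ell\}})$, and let $U'$ be obtained from $U$ by replacing $G(\Zl)$ with $U'_\ell$. We have $Y_G(U') = Y_G(U)_{\QQ(\mu_\ell)}$, so we obtain a class
  \[ \xi_\ell = \iota_{1,*}\Eis_{\uPhi} - \iota_{\eta, *}\Eis_{\uPhi} \in H^4\big(Y_G(U)_{\QQ(\mu_\ell)}, \cV^\vee(3-q)\big). \]

  \emph{Integrality.} A rational scalar $x$ acts on the Eisenstein symbol of weight $t_i$ as $x^{-t_i}$. Our choice at $v_0$ therefore replaces each Eisenstein class by its usual smoothing ${}_{c}\Eis$, with $c = v_0$. By Kings' theorem \cite[\S 7.2]{LSZ}, these smoothed classes have coefficients in a fixed lattice at every level fixing the Schwartz function, provided that the latter is integer-valued and supported on $\Zp^2$ at $p$. Cup product, pushforward along finite morphisms of smooth varieties, and translation by $\eta \in G(\Ql)$ all preserve $p$-integrality. The branching map between the coefficient sheaves does not depend on $\ell$. Hence all the $\xi_\ell$ come from cohomology with coefficients in one lattice sheaf $\mathcal{D}$ on $Y_G(U)$.

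  By \S\ref{ss:galois}, there is a spherical Hecke operator $\mathsf{T}$, with coefficients in $\ZZ$, which kills the finitely generated module $H^4(Y_G(U)_{\QQbar}, \mathcal{D})$ and acts on the $\Pif^\vee$-part of $H^3$ by a scalar $\lambda \ne 0$. We let it act on $Y_G(U)_{\QQ(\mu_\ell)}$ by base extension. The Hochschild--Serre spectral sequence sends $\mathsf{T}\xi_\ell$ to $H^1(\QQ(\mu_\ell), H^3(Y_G(U)_{\QQbar}, \mathcal{D}))$. Define
  \[ z_\ell = \frac{\vol(J_S)}{\ell\, \lambda\, \wZ_S}\,\langle w, \mathsf{T}\xi_\ell\rangle. \]
  Since $\ell$ is a $p$-adic unit, (a) holds. Abel--Jacobi images of homologically trivial motivic classes lie in $\Hg$, whatever the reduction of the variety \cite[Theorem B]{NN}. This gives (b).

  \emph{Character components.} The geometric cohomology of $Y_G(U')$ is induced, from $\QQ(\mu_\ell)$ to $\QQ$, from that of $Y_G(U)$. Under $\tw_\omega$, pairing with $w_\omega$ at level $U'$ becomes the sum of the pairings with $w$ on the $\ell - 1$ copies of $Y_G(U)_{\QQbar}$, weighted by $\omega$. By Shapiro's lemma and (E1), the left-hand side of (d) is thus
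  \[ \frac{1}{\ell\, \wZ_S \vol(J_\ell)}\, \tw_\omega \res_{F_\ell} z^{[\Pi \otimes \omega, q, r]}(w_\omega - \eta w_\omega, \uPhi). \]
  Expand this using (E3), writing the index of summation as $(\chi_1'\omega, \chi_2'\omega)$. For a non-zero term, $\chi_i'$ must agree with $\chi_i$ on $\ZZ_v^\times$ for all $v \ne \ell$, by the choice of $\uPhi$. It must also be unramified at $\ell$, by Lemma \ref{lem:tame}. So only $\uchi' = \uchi$ contributes. The primes of $S$ give the factor $\wZ_S$, since $\omega$ is trivial there; the prime $\ell$ gives the factor in Lemma \ref{lem:tame}; and all other primes give $1$. This proves (d), and (c) is the case $\omega = 1$.
 \end{proof}

\section{Selmer groups}

 Throughout this section $V$ is an irreducible summand of $W = \rho_\Pi^*(-q)$, and $V' = V^*(1)$. Let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S \cup \{\infty\}$, and put $a = k - 2q$. The two key properties of $W$ are these.
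 \begin{itemize}
  \item For $v \notin S$, the eigenvalues of $\Frob_v$ are Weil numbers of absolute value $v^{a/2}$, and $a \ge 3$.
  \item None of the Hodge--Tate weights $-q,\ r_2 + 1 - q,\ r_1 + 2 - q,\ k - q$ equals $a/2$.
 \end{itemize}

\subsection{Tame systems}

 \begin{definition}
  A \emph{tame system} for $V$ consists of a class $c \in H^1(\QQ, V)$ and classes $c_\ell \in H^1(\QQ(\mu_\ell), V)$, for $\ell \notin S$, which satisfy (a) and (b) of Proposition \ref{prop:system} and the relation $\cores_\QQ c_\ell = u(\Frob_\ell)\, c$.
 \end{definition}

 Since $a \ne 2$, there is no non-zero Frobenius-equivariant map from tame inertia at $v \notin S$ to $V$, even over a finite extension of $\QQ_v$. So these classes are automatically unramified outside $S$.

 Let $K_n = \QQ(\mu_{2p^n},\, v^{1/p^n} : v \in S)$ and $K_\infty = \bigcup_n K_n$. The group $\Gal(K_\infty/\QQ(\mu_{p^\infty}))$ is abelian, and $G_\QQ$ acts on it by conjugation through $\varepsilon$. If $\ell$ splits completely in $K_n$, then $-1$ and the elements of $S$ are $p^n$-th powers mod $\ell$, so $p^n$ divides $[F_\ell : \QQ]$.

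 \begin{lemma}\label{lem:elements} \
  \begin{enumerate}[(i)]
   \item There are an integer $\lambda > 1$ and an element $g_0 \in G_S$ which acts on $W$ as $\lambda^a$ and has $\varepsilon(g_0) = \lambda^2$.
   \item There is $\gamma \in G_S$, trivial on $K_\infty$, such that $\gamma - 1$ is invertible on $W$. In particular $u(\gamma) \ne 0$.
  \end{enumerate}
 \end{lemma}

 \begin{proof}
  Regard $W \oplus \Qp(1)$ as a $\Qp$-linear representation. Let $\Gamma$ be the image of $G_S$ and $\mathfrak{h}$ its Lie algebra.

  For (i) we use Deligne's argument. Taking absolute values shows that any multiplicative relation among the eigenvalues of $\Frob_v$ is also satisfied by those of $(x^a, x^2)$, for every $x$. So the Zariski closure of $\Gamma$ contains the cocharacter $x \mapsto (x^a, x^2)$. The image of a Hodge--Tate representation of $G_\QQ$ is open in the $\Qp$-points of its Zariski closure \cite[Th\'eor\`eme 1]{Bog}. We may therefore take $\lambda = 1 + p^m$ with $m$ large.

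  For (ii), Sen's theorem \cite{Sen} shows that $\mathfrak{h} \otimes \CC_p$ contains an element $(\Theta, 1)$, where the eigenvalues of $\Theta$ are the Hodge--Tate weights of $W$. By (i) it also contains $(\Theta - a/2, 0)$, whose first entry is invertible. Hence the determinant does not vanish identically on $\{X : (X, 0) \in \mathfrak{h}\}$. Choose a small invertible $X$ in this space, and let $\gamma_1 \in G_S$ map to $(\exp X, 1)$. Then $\gamma = g_0\gamma_1 g_0^{-1}\gamma_1^{-\lambda^2}$ is trivial on $K_\infty$. It acts on $W$ as $\exp((1 - \lambda^2)X)$, which does not have the eigenvalue $1$.
 \end{proof}

\subsection{Local conditions at bad primes}

 At ramified primes $\Hf$ can be smaller than $\Hg$, so the following statement needs proof.

 \begin{proposition}\label{prop:finite}
  For any tame system, $c \in \Hf(\QQ, V)$.
 \end{proposition}

 \begin{proof}
  Let $T \subset V$ be a lattice as in (a). Fix $v \in S$, and let $E_n/\QQ_v$ be the unramified extension of degree $p^n$.

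  The Kummer homomorphism $\kappa : G_{\QQ(\mu_{p^\infty})} \to \Zp(1)$ of the number $v$ is non-zero. Multiplying $\gamma$ by a highly divisible power of an element outside its kernel, we find $\gamma' \in G_{\QQ(\mu_{p^\infty})}$ with $u(\gamma') \ne 0$ and $\kappa(\gamma') \ne 0$. Given $n$, choose $\ell$ with $\Frob_\ell$ sufficiently close to $\gamma'$. Then $u(\Frob_\ell)$ has the same valuation as $u(\gamma')$, and the order of $v$ mod $\ell$ is divisible by $p^n$. So the completions of $\QQ(\mu_\ell)$ above $v$ contain $E_n$. It follows that $x = u(\gamma')\loc_v c$ is, for every $n$, the corestriction of a class $x_n$ coming from $H^1(E_n, T)$. If $v = p$, then also $x_n \in \Hg(E_n, V)$.

  We now regard $V$ and $V'$ as $\Qp$-vector spaces, and let $T' \subset V'$ be the dual lattice. Under local duality, $\Hf$ is the exact annihilator of $\Hf$, and at $p$ the space $\He$ is the exact annihilator of $\Hg$ \cite[Proposition 3.8]{BK}. We must show that $\langle x, b \rangle = 0$ for $b \in \Hf(\QQ_v, V')$.

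  If $v \ne p$, we may assume that $b$ is represented by an unramified cocycle in $T'$. For each $m$, its reduction mod $p^m$ becomes trivial over $E_n$ when $n$ is large. So $\langle x, b\rangle = \langle x_n, \res b \rangle$ is divisible by every power of $p$.

  Suppose $v = p$. Let $\mathbf{D} = \mathbf{D}_{\cris}(V')$, and choose $j \ge 0$ with $\mathbf{D} \subset t^{-j}B_{\cris}^+ \otimes V'$. We use the exact sequence of Banach spaces
  \[ 0 \to \Qp \to t^{-j}\Fil^j B_{\cris}^+ \xrightarrow{\,1 - \varphi\,} t^{-j}B_{\cris}^+ \to 0 \]
  of \cite[Th\'eor\`eme 5.3.7]{Fon}. After tensoring with $V'$, it gives connecting maps $\delta_n : E_n \otimes \mathbf{D} \to H^1(E_n, V')$. These have three properties.
  \begin{itemize}
   \item By the open mapping theorem, there is a lattice $M \subset \mathbf{D}$ such that $\delta_n(\cO_{E_n} \otimes M)$ lies in the image of $H^1(E_n, T')$ for all $n$.
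   \item The image of $\delta_n \circ (1 - \varphi)$ lies in $\He$. Indeed, if $(1-\varphi)\beta = (1-\varphi)y$ with $y \in E_n \otimes \mathbf{D}$, then the cocycle $(g-1)\beta$ is the coboundary of $\beta - y \in B_{\cris}^{\varphi = 1} \otimes V'$.
   \item $\Hf(\Qp, V') = \He(\Qp, V') + \delta_0(\mathbf{D})$. Indeed, if $b$ is the coboundary of $\beta \in B_{\cris} \otimes V'$, then $(1-\varphi)\beta \in \mathbf{D}$, and $b - \delta_0((1-\varphi)\beta) \in \He$ for the same reason.
  \end{itemize}
  So it suffices to prove that $\langle x, \delta_0 y\rangle = 0$ for $y \in M$. Write the linear form $y \mapsto \langle x_n, \delta_n y \rangle$ on $E_n \otimes \mathbf{D}$ as $\Tr_{E_n/\Qp} \zeta_n(y)$, with $\zeta_n \in E_n \otimes \mathbf{D}^*$. The first property, and the fact that $E_n$ is unramified, give $\zeta_n \in \cO_{E_n} \otimes M^*$. The second gives $\varphi\zeta_n = \zeta_n$. The $\varphi$-invariants of $(\bigcup_n E_n) \otimes \mathbf{D}^*$ have dimension at most $\dim \mathbf{D}$ over $\Qp$, so they lie in $E_{n_0} \otimes \mathbf{D}^*$ for some $n_0$. For $y \in M$ and $n \ge n_0$ we obtain
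  \[ \langle x, \delta_0 y \rangle = \langle x_n, \delta_n y\rangle = p^{n - n_0}\Tr_{E_{n_0}/\Qp}\zeta_n(y) \in p^{n - n_0}\Zp. \]
  Letting $n \to \infty$ completes the proof.
 \end{proof}

\subsection{Vanishing of the dual Selmer group}

 Let $\cF$ be a collection of subspaces $\cF_v \subseteq H^1(\QQ_v, V)$, for $v \in S$, and let $\cF^\perp$ be the collection of their annihilators. These define Selmer groups $H^1_{\cF}(V) \subseteq H^1(G_S, V)$ and $H^1_{\cF^\perp}(V') \subseteq H^1(G_S, V')$. The decomposition groups at $S$ lie in $G_{F_\ell}$, so the following definition makes sense.

 \begin{definition}
  A tame system is \emph{of type $\cF$} if $\loc_v \sigma(\cores_{F_\ell} c_\ell) \in \cF_v$ for all $\ell \notin S$, $v \in S$ and $\sigma \in \Gal(F_\ell/\QQ)$.
 \end{definition}

 Summing over $\sigma$ shows that in this case $c \in H^1_\cF(V)$.

 \begin{proposition}\label{prop:dual}
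  If there is a tame system of type $\cF$ with $c \ne 0$, then $H^1_{\cF^\perp}(V') = 0$.
 \end{proposition}

 \begin{proof}
  Let $T$ be an $\cO$-lattice as in (a), and put $T' = \Hom_\cO(T, \cO(1))$. The torsion in $H^1(\QQ, T)$ is finite. After multiplying the whole system by a constant, we may therefore assume that the classes have coefficients in $T$ and that the norm relations hold integrally. Suppose that $b \in H^1_{\cF^\perp}(V')$ is non-zero. Scaling $b$, we represent $b$ and $c$ by cocycles $G_S \to T'$ and $G_S \to T$.

  \emph{Step 1: a mixed extension.} The class $b \cup c$ is locally trivial at $S$, and $H^2(G_S, L(1))$ injects into $\bigoplus_{v \in S} H^2(\QQ_v, L(1))$. So after scaling $b$ again, there is a continuous cochain $e : G_S \to \cO(1)$ with $de = -b \cup c$. Explicitly,
  \begin{equation}\label{eq:e}
   e(gg') = e(g) + \varepsilon(g)e(g') + \langle b(g), g\,c(g')\rangle.
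  \end{equation}
  Fix a basis of $\Zp(1)$, and define continuous $\cO$-valued functions on $G_S$ by
  \[ D(g) = \det(g - 1 \mid T), \qquad h(g) = D(g)e(g) - \big\langle b(g),\, g \operatorname{adj}(g - 1)\, c(g)\big\rangle, \]
  where $\operatorname{adj}$ denotes the adjugate of an endomorphism of $T$.

  \emph{Step 2: reciprocity.} We claim that
  \begin{equation}\label{eq:recip}
   u(g)D(g)h(g) = 0 \qquad\text{for all $g \in G_S$ trivial on $K_\infty$.}
  \end{equation}
  By Chebotarev's theorem and continuity, it is enough to show that $2u(\phi)D(\phi)h(\phi) \equiv 0 \bmod p^n$ whenever $\phi$ is a Frobenius element at a prime $\ell \notin S$ which splits completely in $K_n$. Write $u = u(\phi)$, $D = D(\phi)$ and $R = \cO/p^n$. Choose a surjection $\theta : \Gal(F_\ell/\QQ) \to \ZZ/p^n$.

  By Shapiro's lemma, $\cores_{F_\ell}c_\ell$ is represented by a cocycle of $G_{S \cup \{\ell\}}$ in $T \otimes \cO[\Gal(F_\ell/\QQ)]$. We may choose it so that its image under the augmentation is exactly $uc$. Apply the ring homomorphism $\cO[\Gal(F_\ell/\QQ)] \to R[X]/(X^2)$ given by $\sigma \mapsto 1 + \theta(\sigma)X$. The result is $uc + Xf$, where $f$ is a $1$-cochain in $T/p^n$ with $df = -u\,\theta \cup c$. The pointwise product $\theta c$ satisfies $d(\theta c) = -\theta \cup c - c \cup \theta$. So $f' = u\,\theta c - f$ satisfies $df' = -u\, c \cup \theta$, and
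  \[ m = b \cup f' + u\, e \cup \theta \]
  is a $2$-cocycle with values in $R(1)$. The sum of its local invariants is zero. We compute these one at a time.

  At primes outside $S \cup \{\ell\}$ the cocycle is unramified, so the invariant vanishes. The invariant at $\infty$ is killed by $2$.

  At $v \in S$ the character $\theta$ is trivial, so $m = -b \cup f$ locally. Here the class of $f$ is the reduction of a $\ZZ$-linear combination of the classes $\loc_v\sigma(\cores_{F_\ell}c_\ell) \in H^1(\QQ_v, T)$. Each of these pairs to $0 \in \cO$ with $b$, because the system is of type $\cF$. So $\inv_v m = 0$. We deduce that $2\inv_\ell m = 0$.

  Finally, restrict to the decomposition group at $\ell$ to which $\phi$ belongs. There $b$, $c$ and $e$ are unramified, and $Dc = dy$ with $y = \operatorname{adj}(\phi - 1)c(\phi) \in T$. Hence $f'' = Df' + u\, y \cup \theta$ and $e'' = De - b \cup y$ are cocycles, and
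  \[ Dm = b \cup f'' + u\, e'' \cup \theta. \]
  The unramified class $b$ is killed by $\det(\phi - 1 \mid T')$. Since $\ell \equiv 1 \bmod p^n$, this determinant is a unit multiple of $D$ in $R$, so $D$ kills the class of $b \cup f''$. The cocycle $e''$ is an unramified homomorphism to $R(1)$ with $e''(\phi) = h(\phi)$, and $\theta$ is totally ramified at $\ell$. By the formula for the tame symbol, $\inv_\ell(e'' \cup \theta)$ is a unit multiple of $h(\phi)$. Thus $D^2\inv_\ell m$ is a unit multiple of $uDh(\phi)$. This proves \eqref{eq:recip}.

  \emph{Step 3: a commutator.} Let $\Delta \subset G_S$ be the kernel of the action on $W \oplus \Qp(1)$. The element $g_0$ of Lemma \ref{lem:elements} is central in $G_S/\Delta$. It acts on $V$ and $V'$ by the scalars $\lambda^a$ and $\lambda^{2-a}$, which differ from each other and from $1$. So $H^1(G_S/\Delta, V)$ and $H^1(G_S/\Delta, V')$ vanish, and $b$ and $c$ restrict to non-zero $G_S$-equivariant homomorphisms on $\Delta$. Since $V$ is irreducible, it is spanned by $c(\Delta)$. We can therefore find $g_1, g_2 \in \Delta$ with $\langle b(g_1), c(g_2)\rangle \ne 0$. By \eqref{eq:e},
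  \[ e(g_1g_2g_1^{-1}g_2^{-1}) = \langle b(g_1), c(g_2)\rangle - \langle b(g_2), c(g_1)\rangle. \]
  Conjugating $g_1$ by $g_0$ multiplies the two terms by $\lambda^{2-a}$ and $\lambda^a$ respectively. Doing so if necessary, we obtain a commutator $\delta$ of elements of $\Delta$ with $e(\delta) \ne 0$.

  We have $b(\delta) = c(\delta) = 0$, and $\delta$ is trivial on $K_\infty$, which is abelian over $\QQ(\mu_{p^\infty})$. For the element $\gamma$ of Lemma \ref{lem:elements} it follows that
  \[ u(\gamma\delta)D(\gamma\delta) = u(\gamma)D(\gamma) \ne 0, \qquad h(\gamma\delta) - h(\gamma) = D(\gamma)e(\delta) \ne 0. \]
  So \eqref{eq:recip} fails for $\gamma$ or for $\gamma\delta$, a contradiction.
 \end{proof}

\section{The universal class}

\subsection{Proof of Theorem \ref{thmA}}\label{ss:proofA}

 By Theorem \ref{thmB}, we may continue to assume that $\Pif$ is generic. Let $V$ be an irreducible summand of $V_\Pi^*(-q)$; by Lemma \ref{lem:summands} it is also a summand of $W$. Suppose that $\cF_v = \Hf(\QQ_v, V)$ for $v \ne p$, and that $\cF_p$ has codimension $j$ in $\Hf(\Qp, V)$. Neither $V$ nor $V'$ has Galois invariants, so Poitou--Tate duality gives
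 \begin{equation}\label{eq:PT}
  \dim H^1_\cF(V) - \dim H^1_{\cF^\perp}(V') = \dim \frac{\mathbf{D}_{\dR}(V)}{\Fil^0} - \dim H^0(\mathbf{R}, V) - j =
  \begin{cases} 1 - j & \text{if } V = V_\Pi^{\circ *}(-q), \\ -j & \text{otherwise.} \end{cases}
 \end{equation}
 For the second equality, note that $\dim \mathbf{D}_{\dR}(V)/\Fil^0$ counts the positive Hodge--Tate weights of $V$, that $-q$ is the only weight of $W$ which is not positive, and that $\dim H^0(\mathbf{R}, V) = \frac12 \dim V$ by Lemma \ref{lem:summands}.

 Let $(r, \uchi)$ be admissible. Choose $S$ as in Proposition \ref{prop:system}, and project the classes constructed there to $V$. This gives a tame system whose class $c$ is the $V$-component of $z_{\can}^{[\Pi, q, r]}(\uchi)$. Proposition \ref{prop:finite}, applied to each summand, shows that $z_{\can}^{[\Pi, q, r]}(\uchi)$ lies in $\Hf$.

 The same conclusion holds with any twist $\Pi \otimes \omega$ in place of $\Pi$. By Proposition \ref{prop:system}(d) and Fourier inversion on $\Gal(F_\ell/\QQ)$, each $\sigma(\cores_{F_\ell}z_\ell)$ is a linear combination of the classes
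 \begin{equation}\label{eq:twists}
  \tw_\omega\res_{F_\ell} z_{\can}^{[\Pi \otimes \omega, q, r]}(\chi_1\omega, \chi_2\omega),
 \end{equation}
 with coefficients independent of $(r, \uchi)$. As $\tw_\omega$ commutes with the decomposition groups at $S$, our tame system is of type $\cF$, where $\cF_v = \Hf(\QQ_v, V)$ for all $v \in S$.

 Suppose that $c \ne 0$. Then $\Hf(\QQ, V') = 0$ by Proposition \ref{prop:dual}, while $\Hf(\QQ, V) \ne 0$. By \eqref{eq:PT} with $j = 0$, we must have $V = V_\Pi^{\circ *}(-q)$ and $\dim \Hf(\QQ, V) = 1$.

 Hence every canonical class lies in $\Hf(\QQ, V_\Pi^{\circ *}(-q))$. If any one of them is non-zero, this space is a line and $\Hf(\QQ, V_\Pi^\circ(1+q)) = 0$. The canonical classes span $\cZ(\Pi, q)$ by (E3), so the theorem follows. \qed

\subsection{The regulator formula}

 Assume now the hypotheses of Theorem \ref{thmC}. We recall what we need from \cite[\S 5]{LZ}. The representation $V_\Pi$ is crystalline at $p$, and the Bloch--Kato logarithm identifies $\Hf(\Qp, V_\Pi^*(-q))$ with the dual of $\Fil^1 \mathbf{D}_{\dR}(V_\Pi)$. Let $\alpha, \beta$ be the two eigenvalues of $\varphi$ of smallest valuation. The space
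 \begin{equation}\label{eq:line}
  \mathbf{D}_{\cris}(V_\Pi)^{(\varphi - \alpha)(\varphi - \beta) = 0} \cap \Fil^1
 \end{equation}
 is a line, which maps isomorphically to the graded piece of degree $r_2 + 1$. Let $\nu$ be a basis of it.

 Let $(r, \uchi)$ be admissible, with $\uchi$ unramified at $p$, and let $\cL_{p, \nu}(\Pi, \uchi)$ be the $p$-adic $L$-function of \cite{LPSZ}, a measure on $\Zp^\times \times \Zp^\times$. We use two formulae.

 \begin{enumerate}
  \item[(R1)] For each finite-order character $\xi$ of $\Zp^\times$ with $\xi(-1) = -(-1)^r\chi_2(-1)$,
  \[ \cL_{p, \nu}(\Pi, \uchi; \xi, r) = C(\Pi, \nu, \xi)\, R_p(\Pi \otimes \chi_2^{-1}, \mathrm{id}, r)\, \Lambda\left(\Pi \otimes \chi_2^{-1}, \tfrac{1 - r_1 + r_2}{2} + r\right), \]
  where $R_p$ is an Euler factor and $C(\Pi, \nu, \xi)$ is independent of $(r, \uchi)$. This is \cite[Theorem 5.3.6]{LZ}, with the periods and the factors belonging to the first variable collected into $C$.

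  \item[(R2)] There are non-zero Euler factors $\cE_p$, depending only on their displayed arguments, such that
  \[ \big\langle \nu, \log z_{\can}^{[\Pi, q, r]}(\uchi) \big\rangle = \frac{(-2)^q(-1)^{r_2 - q + 1}(r_2 - q)!}{\cE_p(\Pi, q)\,\cE_p(\Pi \otimes \chi_2^{-1}, r_2 + 1 + r)}\,\cL_{p, \nu}(\Pi, \uchi; -1 - r_2 + q, r). \]
  This is stated in \cite[Theorem 5.4.1]{LZ} and proved in \cite[Theorem A]{LZ26}.
 \end{enumerate}
 By \cite[Note 5.4.2]{LZ}, the ratio
 \begin{equation}\label{eq:sign}
  \epsilon(r, \uchi) = R_p(\Pi \otimes \chi_2^{-1}, \mathrm{id}, r)\, /\, \cE_p(\Pi \otimes \chi_2^{-1}, r_2 + 1 + r)
 \end{equation}
 is a sign. Put $\Lambda(r, \uchi) = \epsilon(r, \uchi)\,\Lambda(\Pi \otimes \chi_2^{-1}, \frac{1 - r_1 + r_2}{2} + r)$. This number is unchanged when $(\Pi, \chi_1, \chi_2)$ is replaced by $(\Pi \otimes \omega, \chi_1\omega, \chi_2\omega)$.

 \begin{lemma}\label{lem:logzero}
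  Let $(r, \uchi)$ and $(r', \uchi')$ be admissible and unramified at $p$. Then the class
  \begin{equation}\label{eq:difference}
   c = \Lambda(r', \uchi')\, z_{\can}^{[\Pi, q, r]}(\uchi) - \Lambda(r, \uchi)\, z_{\can}^{[\Pi, q, r']}(\uchi')
  \end{equation}
  satisfies $\langle \nu, \log c\rangle = 0$.
 \end{lemma}

 \begin{proof}
  By admissibility, the parity condition in (R1) reads $\xi(-1) = (-1)^{-1 - r_2 + q}$ for both pairs. So the measure
  \[ \frac{\Lambda(r', \uchi')\,\cL_{p,\nu}(\Pi, \uchi; -, r)}{\cE_p(\Pi \otimes \chi_2^{-1}, r_2 + 1 + r)} - \frac{\Lambda(r, \uchi)\,\cL_{p,\nu}(\Pi, \uchi'; -, r')}{\cE_p(\Pi \otimes \chi_2'^{-1}, r_2 + 1 + r')} \]
  on $\Zp^\times$ kills all finite-order characters of that parity. By density it kills all continuous functions of that parity, including $x \mapsto x^{-1 - r_2 + q}$. Now apply (R2).
 \end{proof}

\subsection{Proof of Theorem \ref{thmC}}\label{ss:proofC}

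 We show that the class \eqref{eq:difference} is itself zero. By Theorem \ref{thmA} it has coefficients in $V = V_\Pi^{\circ *}(-q)$. The line \eqref{eq:line} is stable under the projections onto the summands of $V_\Pi$, and has non-zero image in degree $r_2 + 1$. It therefore lies in $\mathbf{D}_{\dR}(V_\Pi^\circ)$, and
 \[ \cF_p = \{x \in \Hf(\Qp, V) : \langle \nu, \log x\rangle = 0\} \]
 has codimension $1$ in $\Hf(\Qp, V)$. Choose a set $S$ to which Proposition \ref{prop:system} applies for both pairs, and put $\cF_v = \Hf(\QQ_v, V)$ for $v \in S - \{p\}$. Taking the linear combination \eqref{eq:difference} of the two families of classes, and projecting to $V$, we obtain a tame system extending $c$.

 This system is of type $\cF$. Away from $p$ this was shown in \S\ref{ss:proofA}. At $p$, by \eqref{eq:twists}, we need only check that $\loc_p \tw_\omega c^\omega \in \cF_p$ for each character $\omega$ of $\Gal(F_\ell/\QQ)$, where
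 \[ c^\omega = \Lambda(r', \uchi')\, z_{\can}^{[\Pi \otimes \omega, q, r]}(\chi_1\omega, \chi_2\omega) - \Lambda(r, \uchi)\, z_{\can}^{[\Pi \otimes \omega, q, r']}(\chi'_1\omega, \chi'_2\omega). \]
 The representation $\Pi \otimes \omega$ satisfies the hypotheses of Theorem \ref{thmC}. Since the two coefficients are unchanged by twisting, $c^\omega$ is exactly the class \eqref{eq:difference} for $\Pi \otimes \omega$. Finally, $\tw_\omega$ is $G_{\Qp}$-equivariant, and the line \eqref{eq:line} depends only on the local representation at $p$. So the required condition is Lemma \ref{lem:logzero} for $\Pi \otimes \omega$.

 If $c$ were non-zero, Proposition \ref{prop:dual} would give $H^1_{\cF^\perp}(V') = 0$. Then \eqref{eq:PT} with $j = 1$ would give $H^1_\cF(V) = 0$, although this space contains $c$. Hence $c = 0$.

 To conclude, take $r' = r_1 - r_2$ and any $\uchi'$, unramified at $p$, for which $(r', \uchi')$ is admissible. Then $\Lambda(r', \uchi') \ne 0$, since the Euler product converges absolutely at $\frac{1 + r_1 - r_2}{2} \ge 2$. The class
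 \[ z_{\univ}^{[\Pi, q]} = \Lambda(r', \uchi')^{-1}\, z_{\can}^{[\Pi, q, r']}(\uchi') \]
 has the required property, and is the only class that does. \qed

\end{document}
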